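\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{preremark}[theorem]{Remark}
\newenvironment{remark}{\begin{preremark}\rm}{\hfill$\Diamond$\end{preremark}}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{K\"ahler structures on open symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(V,\omega)$ be a connected, noncompact symplectic manifold. Assume that $[\omega]$ is a finite real linear combination of integral classes, which is automatic if $V$ has finite topological type or if $\omega$ is exact. We show that $V$ has an integrable complex structure for which the given form $\omega$ is a K\"ahler form. In particular, every closed symplectic manifold becomes K\"ahler when one point is removed. The complex structure is pulled back from models obtained, following Thiemann and Hall--Kirwin, by evaluating Hamiltonian flows at time $i$. To transfer it to $V$ without changing $\omega$, we prove the $h$-principle for symplectic immersions of an open manifold into a manifold of the same dimension. Gromov's theorem gives such immersions near a polyhedron of positive codimension, and we obtain them on the whole manifold.

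As examples, we show that every symplectic form on $\R^{2n}$, exotic or not, is the K\"ahler form of a flat metric, and that the twisted symplectic form of a magnetic field on a closed manifold is K\"ahler on the entire cotangent bundle.
\end{abstract}

\section{Introduction}

A symplectic manifold $(V,\omega)$ is \emph{K\"ahler} if $V$ has an integrable complex structure $J$ such that $\omega(\cdot,J\cdot)$ is a Riemannian metric. Closed symplectic manifolds often fail to be K\"ahler, as the examples of W. Thurston \cite{Thurston}, D. McDuff \cite{McDuff} and R. Gompf \cite{Gompf} show. The obstructions in these examples depend on compactness. They are not available when $V$ is \emph{open}, by which we mean connected, noncompact and without boundary. This leaves the question of whether every open symplectic manifold is K\"ahler. As far as we know, the question has not been answered in any dimension $2n\geq4$, even for the complement of a point in Thurston's example.

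There are two difficulties. The first is topological. By a theorem of M. Gromov \cite{Gromov69}, an open almost complex manifold has a symplectic form in every cohomology class, so $V$ can have essentially arbitrary topology. The published existence theorems for complex structures on open almost complex manifolds, due to Gromov, P. Landweber \cite{Landweber} and M. Adachi \cite{Adachi77,Adachi79}, cover dimensions $2n\leq6$ and manifolds whose homotopy dimension is at most about $n$. See F. Samuelsen \cite{Samuelsen} for more recent progress. These theorems do not concern K\"ahler metrics.

The second difficulty is that $\omega$ is to be kept fixed. On an open manifold, a deformation of symplectic forms need not come from an isotopy. For instance, all symplectic forms on $\R^{2n}$ with a given orientation can be deformed into one another, and yet for $n\geq2$ some of them admit no symplectic embedding into the standard space \cite{Gromov85}. Finding a K\"ahler form in the deformation class of $\omega$ therefore does not answer the question.

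Positive results are known when $\omega$ comes with additional structure. Weinstein manifolds are Stein up to deformation \cite{CE}. The canonical form of a cotangent bundle is K\"ahler near the zero-section, by the work of Lempert--Sz\H{o}ke \cite{LS} and Guillemin--Stenzel \cite{GS}. The work closest to ours is that of B. Hall and W. Kirwin \cite{HK}. For a closed analytic $2$-form $\beta$ on a compact analytic manifold $M$, they prove that the twisted form $\omega_{\rm can}-\pi^*\beta$ is K\"ahler on a tube around the zero-section of $T^*M$. Their method develops a proposal of T. Thiemann \cite{Thiemann}. One composes functions that are constant along a polarization with a Hamiltonian flow, continues the result to time $i$, and pulls back a complex structure by the resulting map. The symplectic form is never changed, and it turns out to be K\"ahler.

In the present paper, we answer the question affirmatively under a mild condition on the class $[\omega]$. The condition holds for all manifolds of finite type and for all exact or integral forms, and it is not needed in dimension four. We do not know whether it can be dropped for manifolds of infinite type in higher dimensions. We also make no claim that the metrics are complete.

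We deal with the topological difficulty by applying the imaginary-time construction to a convex function of the actions of a family of harmonic oscillators. This gives a transversely K\"ahler foliation on a $2n$-connected manifold. We then twist the foliation by a torus bundle, whose curvature plays the part of a magnetic field and produces the class $[\omega]$. A transfer argument passes from torus bundles to unitary bundles. The tubes of Hall and Kirwin enter at this step, where they show that the relevant classifying space is sufficiently connected. The outcome is an auxiliary K\"ahler manifold $W$ of the same dimension as $V$.

We deal with the second difficulty by immersing $V$ symplectically in $W$. Gromov's $h$-principle \cite[\S3.4.2]{PDR} provides such an immersion near a polyhedron of positive codimension. For open, diffeomorphism-invariant problems one would now compress $V$ into a neighborhood of the polyhedron by an isotopy, but volume forbids a symplectic isotopy of this kind. We show that the compression can be achieved by a symplectic \emph{immersion}.

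Several ingredients come from earlier work. The cut-off Hamiltonian in Section \ref{sec:fold} is the device used in symplectic folding \cite{LM,Schlenk}. The use of complexifications in Section \ref{sec:cocycles} follows Landweber and Adachi. The linear foliations in Section \ref{sec:model} are of the kind studied in \cite{Meersseman,Prato}, and their metrics are related to the toric metrics of \cite{Guillemin,BFMN}. In Section \ref{sec:stable} we approximate a compact group by finite subgroups of the normalizer of a maximal torus, as in \cite{Feshbach}. Finite groups were used in the study of Haefliger structures by Bott and Heitsch \cite{BH}.

\section{Main Results}

We call a class in $H^2(X;\R)$ \emph{admissible} if it is a finite real linear combination of integral classes. The zero class is admissible, and every class is admissible if $H_2(X;\Z)$ is finitely generated.

\begin{theorem}\label{thm:main}
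Let $(V,\omega)$ be an open symplectic manifold of dimension $2n$. Assume that $[\omega]$ is admissible, or that $V$ has the homotopy type of a complex of dimension at most $n+1$. Then $V$ has an integrable complex structure for which $\omega$ is a K\"ahler form.
\end{theorem}

An open $2n$-manifold has the homotopy type of a complex of dimension at most $2n-1$, so the second alternative includes all open four-manifolds.

\begin{corollary}\label{cor:main}
The following hold.
\begin{enumerate}
\item The complement of a point in a closed connected symplectic manifold is K\"ahler.
\item A closed connected symplectic manifold has a compatible almost complex structure whose Nijenhuis tensor is supported in any prescribed nonempty open set.
\item Every relatively compact open subset of an open symplectic manifold is K\"ahler.
\end{enumerate}
\end{corollary}

If $(V,\omega)$ and $(W,\omega')$ are symplectic manifolds of equal dimension, a \emph{formal map} is a continuous bundle map $TV\to TW$ that is a linear symplectic isomorphism on each fiber. The differential of a symplectic immersion is an example. Our second result needs no condition on $[\omega]$.

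\begin{theorem}\label{thm:imm}
Let $(V,\omega)$ and $(W,\omega')$ be symplectic manifolds of the same dimension, with $V$ open. Let $F:TV\to TW$ be a formal map whose underlying map pulls $[\omega']$ back to $[\omega]$. Then $F$ is homotopic, through formal maps, to the differential of a symplectic immersion $V\to W$.
\end{theorem}

Theorem \ref{thm:imm} is proved in Section \ref{sec:fold}. A symplectic immersion between manifolds of equal dimension is a local diffeomorphism, so it pulls back K\"ahler structures. To prove Theorem \ref{thm:main}, it is thus enough to find a K\"ahler manifold that receives a formal map from $V$ with the correct cohomology class. Sections \ref{sec:cocycles}--\ref{sec:stable} prepare the construction of this manifold, and Section \ref{sec:proof} carries it out. The last two sections treat Euclidean space and twisted cotangent bundles, where the target can be written down directly.

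\section{Symplectic immersions in codimension zero}\label{sec:fold}

In this section, $(V,\omega)$ is an arbitrary open symplectic manifold of dimension $2n$. We deduce Theorem \ref{thm:imm} from the following statement.

\begin{theorem}\label{thm:compress}
(Compression) There is a closed, piecewise smooth subpolyhedron $\mathcal{A}\subset V$ of positive codimension with the following property. For every neighborhood $\mathcal{N}$ of $\mathcal{A}$, there is a symplectic immersion $c:V\to V$ with $c(V)\subset\mathcal{N}$ such that $dc$ is homotopic to the identity through formal maps.
\end{theorem}

The proof requires three lemmas. A \emph{box} in $\R^{2n}=(\R^2)^n$ is a product of $n$ closed rectangles. We say that a map $\varphi$, defined on an open subset of $\R^{2n}$, is \emph{confined} to a box $Q$ if it is the identity outside a compact subset of $\Int Q$ and sends points of $Q$ to points of $Q$. This property is preserved by composition and by enlarging $Q$. The first lemma enlarges a hole in the direction of one factor $\R^2$.

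\begin{lemma}\label{lem:one}
Let $B$ and $B^+$ be boxes in $\R^{2n-2}$ with $B\subset\Int B^+$. Let $d$ and $D'$ be disjoint closed rectangles in the interior of a rectangle $D\subset\R^2$. Then there is a symplectic immersion
\[
\psi:\R^{2n}\setminus(B^+\times d)\longrightarrow\R^{2n}\setminus(B\times D')
\]
that is confined to $B^+\times D$.
\end{lemma}

\begin{proof}
Choose a unit-speed curve $[0,\infty)\to d$ that starts along a straight segment perpendicular to a side of $d$, then stays in $\Int d$, and eventually runs forever around a fixed circle. For small $\varepsilon$, its normal exponential map immerses the half-strip $[0,\infty)\times(-\varepsilon,\varepsilon)$ in $d$. Attach this half-strip to $\R^2\setminus d$ along its initial segment. We obtain a surface $\Sigma$ and a local diffeomorphism $\pi:\Sigma\to\R^2$ that is the inclusion on $\R^2\setminus d$ and maps the half-strip into $d$. Give $\Sigma$ the pulled-back area form. The half-strip has infinite area, and $\pi^{-1}(D')$ is a single copy of $D'$.

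Choose a smooth closed disk $D''$ with $D'\subset D''\subset\Int D\setminus d$, and a smooth closed disk of the same area in the interior of the half-strip. By Moser's argument, two such disks in a connected surface are related by a compactly supported Hamiltonian isotopy. Thus there is a Hamiltonian $H_t$, compactly supported in the connected surface $\pi^{-1}(\Int D)$, whose time-one map $h$ carries the disk in the half-strip onto $D''$. It follows that
\begin{equation}\label{eq:miss}
\pi\circ h(\R^2\setminus d)\cap D'=\emptyset.
\end{equation}

Let $\chi$ be a smooth function with compact support in $\Int B^+$ that equals $1$ near $B$. Let $\Theta$ be the time-one map of the compactly supported Hamiltonian $\chi(u)H_t(w)$ on $\R^{2n-2}\times\Sigma$. Define
\[
\psi=(\mathrm{id}\times\pi)\circ\Theta\quad\text{on }\R^{2n-2}\times(\R^2\setminus d),
\]
and let $\psi$ be the identity where $u\notin\operatorname{supp}\chi$. The two definitions agree where both apply, and they give a symplectic immersion confined to $B^+\times D$. Since $d\chi=0$ near $B$, the map $\Theta$ preserves $B\times\Sigma$ and its complement, and it equals $\mathrm{id}\times h$ on $B\times\Sigma$. By (\ref{eq:miss}), the image of $\psi$ misses $B\times D'$.
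\end{proof}

\begin{lemma}\label{lem:point}
Let $Q\subset\R^{2n}$ be a box, let $s\in\Int Q$, and let $C\subset\Int Q$ be compact. Then there is a symplectic immersion
\[
\varphi:\R^{2n}\setminus\{s\}\longrightarrow\R^{2n}\setminus C
\]
that is confined to $Q$.
\end{lemma}

\begin{proof}
We first prove the weaker statement in which $\{s\}$ is replaced by an arbitrary box $Q'\subset\Int Q$. Write $Q=D_1\times\cdots\times D_n$. For each $j$, choose rectangles $D_j^0,\ldots,D_j^n$ in $\Int D_j$, each contained in the interior of the preceding one, so that $C\subset D_1^n\times\cdots\times D_n^n$. Choose a point $p$ with $p_j\in\Int D_j\setminus D_j^0$ for all $j$. There is a Hamiltonian diffeomorphism $g$, compactly supported in $\Int Q$, with $p\in g(\Int Q')$. Around $p_j$, choose rectangles $d_j^0,\ldots,d_j^n$ in $\Int D_j\setminus D_j^0$, again each in the interior of the preceding one, so small that $d_1^0\times\cdots\times d_n^0\subset g(Q')$. Set
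\[
E_k=D_1^k\times\cdots\times D_k^k\times d_{k+1}^k\times\cdots\times d_n^k,\qquad0\leq k\leq n.
\]
Apply Lemma \ref{lem:one} to the $k$th factor, with $d=d_k^{k-1}$, $D'=D_k^k$ and $D=D_k$, and with $B^+$ and $B$ the products of the remaining factors of $E_{k-1}$ and $E_k$. This gives a symplectic immersion $\psi_k:\R^{2n}\setminus E_{k-1}\to\R^{2n}\setminus E_k$ confined to $Q$. The composition $\psi_n\circ\cdots\circ\psi_1\circ g$ is defined on $\R^{2n}\setminus Q'$ and misses $E_n\supset C$, as required.

Now choose boxes $Q=Q_0,Q_1,Q_2,\ldots$, each in the interior of the preceding one, with intersection $\{s\}$. Put $C_0=C$ and $C_k=Q_{k+1}$ for $k\geq1$. By the weaker statement, there are symplectic immersions
\[
\varphi_k:\R^{2n}\setminus Q_{k+2}\longrightarrow\R^{2n}\setminus C_k
\]
confined to $Q_k$. The composition $\varphi_0\circ\cdots\circ\varphi_k$ is defined on $\R^{2n}\setminus Q_{k+2}$ and misses $C$. It agrees with the preceding composition outside $Q_k$. These compositions are therefore eventually constant near every point other than $s$, and their limit is the desired map.
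\end{proof}

The openness of $V$ is used only in the next lemma, which is the usual device of pushing points to infinity.

\begin{lemma}\label{lem:push}
If $S\subset V$ is closed and discrete, there is a symplectic embedding $e:V\to V$ that misses $S$ and is homotopic to the identity through symplectic embeddings.
\end{lemma}

\begin{proof}
Choose an exhaustion $\emptyset=C_0\subset C_1\subset\cdots$ by compact sets, with $C_k\subset\Int C_{k+1}$, such that no component of any $V\setminus C_k$ is relatively compact. Let $e_0$ be the identity. Suppose that $e_{k-1}$ is a symplectomorphism for which $S'=e_{k-1}^{-1}(S)$ misses $C_{k-1}$.

The set $S'\cap C_k$ is finite. Each of its points can be moved out of $C_k$ by a Hamiltonian isotopy supported near an arc in $V\setminus C_{k-1}$ that avoids the other points of $S'$. Doing this for one point at a time, we get a Hamiltonian isotopy, compactly supported in $V\setminus C_{k-1}$, whose time-one map $g_k$ satisfies $g_k(S')\cap C_k=\emptyset$. Put $e_k=e_{k-1}\circ g_k^{-1}$. Then $e_k(C_k)$ misses $S$, and $e_k$ is joined to $e_{k-1}$ by an isotopy that is stationary on $C_{k-1}$. The limit $e$ of the $e_k$ and the concatenation of these isotopies have the required properties.
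\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compress}]
Cover $V$ by the interiors of a locally finite family $Q_1,Q_2,\ldots$ of boxes in Darboux charts. By Sard's theorem, we can translate the boxes slightly in their charts, one at a time, so that their faces are in general position. Then $\mathcal{A}=\bigcup_j\partial Q_j$ is locally a union of faces of coordinate orthants, and it is a closed, piecewise smooth subpolyhedron of codimension one. Choose $s_j\in\Int Q_j\setminus\mathcal{A}$. The set $S$ of these points is closed and discrete.

Given $\mathcal{N}$, we may assume that it is open and disjoint from $S$. Apply Lemma \ref{lem:point} to $Q_j$, $s_j$ and the compact set $Q_j\setminus\mathcal{N}\subset\Int Q_j$. We obtain a symplectic immersion $\varphi_j:V\setminus\{s_j\}\to V$ that is the identity outside $Q_j$ and maps $Q_j\setminus\{s_j\}$ into $\mathcal{N}$. In particular, $\varphi_j$ maps each of $V\setminus S$ and $\mathcal{N}$ into itself. By local finiteness, the infinite compositions
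\[
\Xi_j=\varphi_j\circ\varphi_{j+1}\circ\varphi_{j+2}\circ\cdots:V\setminus S\longrightarrow V\setminus S
\]
are locally finite, and so they are symplectic immersions. Given $x\in V\setminus S$, let $k$ be the largest index with $x\in Q_k$. Then $\varphi_k(x)\in\mathcal{N}$, and hence $\Xi_1(x)=\varphi_1\circ\cdots\circ\varphi_k(x)\in\mathcal{N}$. We set $c=\Xi_1\circ e$, with $e$ as in Lemma \ref{lem:push}.

It remains to find the homotopy. The set $Q_j\setminus\{s_j\}$ deformation retracts onto $\partial Q_j$, where $d\varphi_j$ is the identity. Thus $d\varphi_j$ is homotopic to the inclusion through formal maps from $V\setminus\{s_j\}$ to $V$ that are the identity outside $Q_j$. Composing with $d\Xi_{j+1}$ gives a homotopy from $d\Xi_j$ to $d\Xi_{j+1}$. On any compact set, $\Xi_j$ is the identity and this homotopy is stationary for all large $j$. The homotopies therefore concatenate to one from $d\Xi_1$ to the inclusion. Hence $dc$ is homotopic to $de$, and so to the identity.
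\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imm}]
We use Gromov's local $h$-principle \cite[\S3.4.2]{PDR}, \cite[\S16.4]{EM}. It states that if $F$ is as in the theorem and $\mathcal{A}\subset V$ is a subpolyhedron of positive codimension, then on some neighborhood $\mathcal{N}$ of $\mathcal{A}$, the map $F$ is homotopic through formal maps to the differential of a symplectic immersion $g:\mathcal{N}\to W$. Take $\mathcal{A}$ and then $c$ from Theorem \ref{thm:compress}. The map $g\circ c$ is a symplectic immersion of $V$. Its differential is homotopic to $F\circ dc$, and hence to $F$.
\end{proof}

\section{K\"ahler cocycles and magnetic tubes}\label{sec:cocycles}

From now until the end of Section \ref{sec:proof}, we assume that $n\geq2$. In this section, we recall Haefliger's theory for K\"ahler structures and estimate the connectivity of its classifying space.

Let $\mathcal{K}$ be the disjoint union of all open subsets of $\C^n$ equipped with smooth K\"ahler forms, and let $\Gamma$ be the groupoid of germs of holomorphic isometries of $\mathcal{K}$, with the sheaf topology. A \emph{K\"ahler cocycle} on a space $X$ is a Haefliger $\Gamma$-structure. It is given by an open cover $\{U_\alpha\}$, continuous maps $f_\alpha:U_\alpha\to\mathcal{K}$, and a continuous cocycle $\gamma_{\alpha\beta}:U_\alpha\cap U_\beta\to\Gamma$, where $\gamma_{\alpha\beta}(x)$ sends $f_\beta(x)$ to $f_\alpha(x)$. A K\"ahler manifold of complex dimension $n$ carries such a cocycle, and so does a manifold with a transversely K\"ahler foliation of complex codimension $n$. Cocycles pull back under continuous maps. Two cocycles are \emph{homotopic} if they are the ends of a cocycle on $X\times[0,1]$.

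The differentials of the $\gamma_{\alpha\beta}$ define a rank $n$ complex vector bundle $\nu$, the \emph{normal bundle}. The \v{C}ech--de Rham construction, applied to germs of the K\"ahler form, defines a class $\kappa\in H^2(X;\R)$. Both are natural under pullback. For a foliation, $\kappa$ is the class of the transverse K\"ahler form. A cocycle is \emph{framed} if a trivialization of $\nu$ is given. We use two standard facts \cite{Haefliger70,Haefliger71}.

\begin{enumerate}
\item[(H1)] On CW complexes, homotopy classes of K\"ahler cocycles are classified by a space $B\Gamma$. Homotopy classes of framed cocycles are classified by the homotopy fiber $\overline{B\Gamma}$ of $\nu:B\Gamma\to BU(n)$.
\item[(H2)] Let $V$ be a $2n$-manifold with no compact component. If the normal bundle of a K\"ahler cocycle on $V$ is isomorphic to $TV$ as a real bundle, then the cocycle is homotopic to the cocycle of a K\"ahler structure on $V$.
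\end{enumerate}

Fact (H2) is the Gromov--Phillips transversality theorem, applied to the foliation that the cocycle defines near the zero-section of its normal bundle.

\begin{theorem}\label{thm:conn}
(Connectivity) The homotopy fiber of
\[
(\nu,\kappa):B\Gamma\longrightarrow BU(n)\times K(\R,2)
\]
is $n$-connected.
\end{theorem}

We first show that changing a K\"ahler potential does not change the homotopy class of a cocycle on a sphere of small dimension.

\begin{lemma}\label{lem:potential}
Let $U$ be a complex $n$-manifold with a continuous trivialization of its tangent bundle. Let $\omega_0$ and $\omega_1=\omega_0+i\partial\bar\partial u$ be K\"ahler forms on $U$. If $k<2n$ and $s:S^k\to U$ is continuous, then the framed cocycles $s^*(U,\omega_0)$ and $s^*(U,\omega_1)$ are homotopic.
\end{lemma}

\begin{proof}
Let $U'$ be a relatively compact open neighborhood of $s(S^k)$. Cover $\overline{U'}$ by coordinate balls $B_1,\ldots,B_l$, so small that any ball meeting $s(S^k)$ lies in $U'$. Choose smooth functions $\chi_p$, compactly supported in $B_p$, whose sum is $1$ on $\overline{U'}$. For a large integer $N$, consider the forms
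\[
\omega_0+\frac1N\,i\partial\bar\partial\big((j+\chi_1+\cdots+\chi_p)u\big),\qquad0\leq j<N,\quad0\leq p\leq l.
\]
On $U'$, each is within $O(1/N)$ of a convex combination of $\omega_0$ and $\omega_1$, so each is K\"ahler. They form a chain from $\omega_0$ to $\omega_1$ in which consecutive terms differ only on the support of a single $\chi_p$.

If $B_p$ misses $s(S^k)$, the two terms induce the same framed cocycle. Otherwise $B_p\subset U'$. Since $k<2n$, we can deform $s$ in $U'$ so that it misses the center of $B_p$, and then push it radially off $\operatorname{supp}\chi_p$. The two terms induce the same framed cocycle under the deformed map. They therefore induce homotopic ones under $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
The fiber in question is the homotopy fiber of $\kappa:\overline{B\Gamma}\to K(\R,2)$. By the exact homotopy sequence, it suffices to prove two statements: every class in $H^2(S^2;\R)$ is the class of a framed cocycle, and a framed cocycle on $S^k$ with $0\leq k\leq n$ and $\kappa=0$ is homotopic to a constant one.

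For the first statement, let $\beta$ be any constant multiple of the area form of $S^2$. By Hall and Kirwin \cite[Thms.\ 2.1 and 2.2]{HK}, the form $\omega_{\rm can}-\pi^*\beta$ is K\"ahler on a tube in $T^*S^2$, and the zero-section is totally real. Take the product of this tube with $\C^{n-2}$ and restrict its cocycle to the zero-section. The normal bundle is $(TS^2\otimes\C)\oplus\C^{n-2}$, which is trivial, and $\kappa=-[\beta]$ is arbitrary.

For the second statement, pull the cocycle back to the parallelizable manifold $W=S^k\times\R^{2n-k}$. By (H2), after a homotopy it is the cocycle of a K\"ahler structure on $W$. The K\"ahler form $\omega_W$ is exact, and the framing gives a complex trivialization of $TW$.

Let $M=S^k\times(S^1)^{n-k}$. The bundle $TM\otimes\C$ is stably trivial of rank $n$ over an $n$-manifold, so it is trivial; fix a trivialization. Gromov's $h$-principle for totally real immersions \cite[\S19.3]{EM} says that any fiberwise complex isomorphism from $TM\otimes\C$ to the tangent bundle of a complex $n$-manifold is homotopic to the complexified differential of a totally real immersion. We thus have totally real immersions
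\[
f_0:M\to W,\qquad f_1:M\to\C^n,
\]
where $f_0$ is homotopic to the projection onto $S^k\times\{0\}$, and where the trivializations of $TW$ and $T\C^n$ both pull back, up to homotopy, to the chosen one.

After approximation, $f_0$ and $f_1$ are real analytic. They then extend to local biholomorphisms on a Stein tubular neighborhood $U$ of $M$ in its complexification \cite{Grauert}. The forms $f_0^*\omega_W$ and $f_1^*\omega_{\C^n}$ are exact K\"ahler forms on the Stein manifold $U$, so they differ by $i\partial\bar\partial u$ for some real function $u$. By Lemma \ref{lem:potential}, they induce homotopic framed cocycles on $S^k\times\{\mathrm{pt}\}\subset U$. The first of these is homotopic to the given cocycle. The second is pulled back from the contractible space $\C^n$.
\end{proof}

\section{Analytic continuation of a toric flow}\label{sec:model}

In this section, we use an imaginary-time flow to construct a transversely K\"ahler foliation on a highly connected manifold. Fix $m>n$ and an $n$-dimensional affine subspace $\Pi\subset\R^m$. We assume that \emph{any $n$ of the functions $x_1,\ldots,x_m$ form a system of affine coordinates on $\Pi$}. Let $\Pi_0$ be the linear subspace parallel to $\Pi$, and let $\mathfrak{k}=\Pi_0^\perp$. By our assumption, a nonzero vector in $\mathfrak{k}\otimes\C$ has at least $n+1$ nonzero entries.

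Let $\Omega\subset\C^m$ be the set of points $(Z_1,\ldots,Z_m)$ at which at most $n$ coordinates vanish. The commuting vector fields $\sum_jv_jZ_j\,\partial/\partial Z_j$, with $v\in\mathfrak{k}\otimes\C$, span a space of dimension $m-n$ at every point of $\Omega$. They define a holomorphic foliation $\mathcal{F}$ of codimension $n$. These vector fields are invariant under the torus $\mathbb{T}^m=(S^1)^m$, so the normal bundle satisfies
\begin{equation}\label{eq:normal}
\nu(\mathcal{F})\oplus\C^{m-n}\cong\Omega\times\C^m
\end{equation}
equivariantly, where $\mathbb{T}^m$ acts trivially on $\C^{m-n}$.

For $z\in\C^m$, write $\mu_j=|z_j|^2/2$ and $\theta_j=\arg z_j$. Choose a smooth function $\eta\geq0$ on $\R$ whose zero set is $(-\infty,2]$. On $\C^m\times\R^m$, define
\[
x_j(z,y)=\mu_j+\eta(\mu_j)y_j.
\]
Let $\mathcal{Z}\subset\C^m$ be the open set on which $\mu_j\leq2$ for at most $n$ indices $j$, and put
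\[
L=\{(z,y)\in\mathcal{Z}\times\R^m\mid x(z,y)\in\Pi\},\qquad\alpha=\sum_jx_j\,d\theta_j,\qquad\omega_L=d\alpha.
\]
The form $\alpha$ is smooth because $x_j=\mu_j$ near $z_j=0$. The torus $\mathbb{T}^m$ acts on $L$ by rotating the $z_j$, and it preserves $\alpha$.

Choose a nondecreasing function $\rho:[0,\infty)\to[0,1]$, smooth and positive on $(0,\infty)$, with $\rho(\mu)=\sqrt{2\mu}$ near $0$ and $\rho(\mu)=1$ for $\mu\geq1$. The function $f_j=\rho(\mu_j)e^{i\theta_j}$ is smooth. It equals $z_j$ near $z_j=0$, and for $\mu_j\geq1$ it is constant along the vertical polarization of the cylinder with coordinates $(x_j,\theta_j)$. As Hamiltonian we take
\[
q=\tfrac12(x_1^2+\cdots+x_n^2),
\]
and we write $q_j=\partial q/\partial x_j$. The vector field $-\sum_jq_j\,\partial/\partial\theta_j$ contracts with $\omega_L$ to give $dq$, and its flow $\Phi_s$ satisfies $f_j\circ\Phi_s=f_je^{-isq_j}$. This expression is entire in $s$. At $s=i$ it defines a $\mathbb{T}^m$-equivariant map
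\begin{equation}\label{eq:Psi}
\Psi=f\circ\Phi_i=(f_1e^{q_1},\ldots,f_me^{q_m}):L\longrightarrow\Omega.
\end{equation}
This map takes the place of the map $\pi\circ\Phi_i$ in \cite{HK}.

\begin{theorem}\label{thm:model}
(Transverse K\"ahler structure) The following hold.
\begin{enumerate}
\item\label{model1} $L$ is a $2n$-connected manifold.
\item\label{model2} $\Psi$ is transverse to $\mathcal{F}$, and $\omega_L$ is a transverse K\"ahler form for the foliation $\Psi^*\mathcal{F}$.
\item\label{model3} For small $\varepsilon>0$, the set
\[
\Delta=\{(z,y)\in L\mid y_j=0\text{ and }|z_j|<\varepsilon\text{ for }j\leq n,\ \ z_k=3\text{ for }k>n\}
\]
is a transversal to this foliation, parametrized by $(z_1,\ldots,z_n)$. Its K\"ahler structure is invariant under rotations and permutations of $z_1,\ldots,z_n$. On the holomorphic tangent space at the center $p_0$ of $\Delta$, these act in the standard way.
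\end{enumerate}
\end{theorem}

\begin{proof}
(\ref{model1}) Let $\tau\subset\{1,\ldots,m\}$ have $n$ elements. The equations of $\Pi$ can be written as
\begin{equation}\label{eq:Pi}
x_k=\mathrm{const}+\sum_{j\in\tau}b_{kj}x_j,\qquad k\notin\tau.
\end{equation}
The open sets on which $\mu_k>2$ for all $k\notin\tau$ cover $\mathcal{Z}$ as $\tau$ varies. On such a set, (\ref{eq:Pi}) can be solved for the $y_k$ with $k\notin\tau$. Thus $L$ is a manifold with local coordinates $(z,(y_j)_{j\in\tau})$, and $L\to\mathcal{Z}$ is a bundle of affine spaces.

The complement of $\Omega$ is a finite union of linear subspaces of real codimension $2n+2$, so $\Omega$ is $2n$-connected. The set $\mathcal{Z}\subset\Omega$ is mapped into itself by dilations with factor at least $1$, and every compact subset of $\Omega$ can be dilated into $\mathcal{Z}$. Hence $\mathcal{Z}$ is $2n$-connected, and so is $L$.

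(\ref{model2}) Fix $p\in L$, choose $\tau$ so that $\mu_k(p)>2$ for $k\notin\tau$, and let $\sigma\subset\tau$ be the set of $j$ with $z_j(p)=0$. Near $p$, choose branches of $\theta_j$ for $j\notin\sigma$, and set
\begin{align*}
\zeta_j&=z_j\exp\Big(i\sum_{k\notin\tau}b_{kj}\theta_k\Big),&&j\in\sigma,\\
\phi_j&=\theta_j+\sum_{k\notin\tau}b_{kj}\theta_k,&&j\in\tau\setminus\sigma.
\end{align*}
Let $g$ be the map to $\C^\sigma\times(\R^2)^{\tau\setminus\sigma}$ with components $\zeta_j$ and $(x_j,\phi_j)$. We have
\[
dx_j=(1+\eta'(\mu_j)y_j)\,d\mu_j+\eta(\mu_j)\,dy_j,
\]
and $\eta'$ vanishes wherever $\eta$ does. It follows that $g$ is a submersion. By (\ref{eq:Pi}), $\omega_L=g^*\omega_0$, where
\[
\omega_0=\frac i2\sum_{j\in\sigma}d\zeta_j\wedge d\bar\zeta_j+\sum_{j\in\tau\setminus\sigma}dx_j\wedge d\phi_j.
\]

Near $\Psi(p)$, the foliation $\mathcal{F}$ is defined by the holomorphic submersion $u$ with components
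\[
u_j=Z_j\prod_{k\notin\tau}Z_k^{b_{kj}},\qquad j\in\tau.
\]
Let $\bar q$ be the restriction of $q$ to $\Pi$, written in the coordinates $(x_j)_{j\in\tau}$. Its Hessian is positive definite, since $x_1,\ldots,x_n$ are also coordinates on $\Pi$. Its derivatives are $\bar q_j=q_j+\sum_{k\notin\tau}b_{kj}q_k$. For $j\in\sigma$, we have $x_j=|\zeta_j|^2/2$ near $p$. For $j\in\tau\setminus\sigma$, we have $\rho(\mu_j)=\rho_j(x_j)$ near $p$, where $\rho_j=\rho$ if $\mu_j(p)<2$ and $\rho_j=1$ otherwise. With matching branches, (\ref{eq:Psi}) now gives $u\circ\Psi=w\circ g$, where
\[
w_j=\zeta_je^{\bar q_j}\quad(j\in\sigma),\qquad\log w_j=\bar q_j+\log\rho_j(x_j)+i\phi_j\quad(j\in\tau\setminus\sigma).
\]

At $g(p)$, we have $\zeta_j=0$ and $dx_j=0$ for $j\in\sigma$. At that point, therefore,
\[
dw_j=e^{\bar q_j}d\zeta_j\quad(j\in\sigma),\qquad d\log w_j=\sum_{l\in\tau\setminus\sigma}K_{jl}\,dx_l+i\,d\phi_j\quad(j\in\tau\setminus\sigma).
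\]
Here $K$ is a principal submatrix of the Hessian of $\bar q$ plus a nonnegative diagonal matrix, so it is symmetric and positive definite. Hence $dw$ is invertible at $g(p)$, and there
\[
\omega_0=\frac i2\sum_{j\in\sigma}e^{-2\bar q_j}dw_j\wedge d\bar w_j+\frac i2\sum_{j,l\in\tau\setminus\sigma}(K^{-1})_{jl}\,d\log w_j\wedge d\,\overline{\log w_l}.
\]
Thus $u\circ\Psi$ is a submersion near $p$, and $\omega_L$ is the pullback under it of a closed form that is positive of type $(1,1)$ at the image of $p$. Since $p$ was arbitrary, Point \ref{model2} follows.

(\ref{model3}) At $p_0$, take $\sigma=\tau=\{1,\ldots,n\}$ and the branches with $\theta_k=0$ on $\Delta$. On $\Delta$ we then have
\[
\omega_L=\frac i2\sum_{j\leq n}dz_j\wedge d\bar z_j,\qquad w_j=z_je^{|z_j|^2/2}.
\]
So $\Delta$ is a product of $n$ copies of a single rotation-invariant K\"ahler disk.
\end{proof}

\section{Stable sections}\label{sec:stable}

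The foliation of Section \ref{sec:model} can be twisted only by torus bundles. In this section, we develop the homotopy theory that lets us pass to unitary bundles. Throughout, $X$ is a finite connected CW complex.

For a fiberwise pointed fibration $C\to X$, let $h_j(C)$ be the $j$th homotopy group of its spectrum of stable sections. Thus $h_0(C)$ is the direct limit over $k$ of the sets of fiberwise pointed homotopy classes of maps $X\times S^k\to\Sigma^k_XC$. We need two standard properties \cite[Part II]{CJ}. Fiberwise cofiber sequences give long exact sequences. Also, the skeleta of $X$ give a natural spectral sequence converging to $h_*(C)$, in which the terms contributing to $h_0(C)$ are the cellular $j$-cochains of $X$ with coefficients in the $j$th stable homotopy group of the fiber, for $0\leq j\leq\dim X$.

For a fibration $E\to X$, let $E_+=E\sqcup X$. A \emph{stable section} of $E$ is an element of $h_0(E_+)$. Its image in $h_0(X\times S^0)$ is represented by a fiberwise self-map of $X\times S^k$, and the degree of this map on a fiber is the \emph{degree} of the stable section. Maps over $X$ carry stable sections to stable sections of the same degree.

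\begin{lemma}\label{lem:desusp}
Suppose that $E\to X$ has $n$-connected fibers and that $\dim X\leq2n+1$. If $E$ has a stable section of degree one, then it has a section.
\end{lemma}

\begin{proof}
The group $h_0(X\times S^0)$ is the stable cohomotopy ring of $X$. Its elements of degree zero are nilpotent, so its elements of degree one are units. The image of $h_0(E_+)$ is an ideal, and therefore contains $1$. Consider the cofiber sequence $E_+\to X\times S^0\to S_XE$, where $S_XE$ is the unreduced fiberwise suspension. By exactness, the image of $1$ in $h_0(S_XE)$ is zero. This image is the stable cohomotopy Euler class of $E$. For $n$-connected fibers and $\dim X\leq2n+1$, the vanishing of that class implies that $E$ has a section; see \cite[\S3]{KW}, where the result is traced to Becker and Larmore.
\end{proof}

Now let $G=U(n)\times U(n')\times U(1)^b$, and let $T$ be its diagonal torus. The normalizer of $T$ is $N=T\rtimes\mathfrak{S}$, where $\mathfrak{S}=S_n\times S_{n'}$ consists of permutation matrices. For $r\geq1$, define finite subgroups
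\[
A_r=\{t\in T\mid t^r=1\},\qquad H_r=A_r\rtimes\mathfrak{S}.
\]
Let $Y_r$ be the double mapping cylinder of the $G$-maps
\[
G/T\longleftarrow G/A_r\longrightarrow G/H_r.
\]

\begin{theorem}\label{thm:stable}
(Stable splitting) For every principal $G$-bundle $P\to X$, there is an $r$ such that $P\times_GY_r\to X$ has a stable section of degree one.
\end{theorem}

\begin{proof}
Order the integers $r$ by divisibility. The spaces $Y_r$ form a direct system, with compatible $G$-maps $Y_r\to G/N$. Fix a prime $p$. The bundles $G/A_r\to G/T$ and $G/H_r\to G/N$ both have fiber $T/A_r$. The map $T/A_r\to T/A_{pr}$ is the $p$th power map of a torus, so it is zero on reduced homology mod $p$. Taking direct limits of Serre spectral sequences, we get
\begin{align*}
\varinjlim H_*(G/A_r;\Z/p)&\cong H_*(G/T;\Z/p),\\
\varinjlim H_*(G/H_r;\Z/p)&\cong H_*(G/N;\Z/p).
\end{align*}
By the Mayer--Vietoris sequence, $\varinjlim H_*(Y_r;\Z/p)\cong H_*(G/N;\Z/p)$.

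Let $C_r$ be the fiberwise mapping cone of $(P\times_GY_r)_+\to(P/N)_+$. In the limit, the reduced homology of its fiber vanishes mod every prime. The limits of the stable homotopy groups of the fiber are therefore uniquely divisible. By the spectral sequence, $\varinjlim h_0(C_r)$ is uniquely divisible, and in particular it is torsion free.

For a closed $G$-manifold $M$, the Becker--Gottlieb transfer \cite{BG} is a stable section of $P\times_GM\to X$ whose degree is the Euler characteristic of $M$. The Euler characteristics of $G/N$ and $G/T$ are $1$ and $|\mathfrak{S}|$. Let $t_N\in h_0((P/N)_+)$ be the transfer for $G/N$, and let $t_T$ be the image in the same group of the transfer for $G/T$.

The space $G/N$ has the rational homology of a point, because its rational cohomology lies in even degrees and its Euler characteristic is $1$. By the spectral sequence, the degree gives an isomorphism $h_0((P/N)_+)\otimes\Q\cong\Q$. Hence $|\mathfrak{S}|\,t_N-t_T$ is a torsion element. The map $G/T\to G/N$ factors through $Y_r$, so $t_T$ maps to zero in $h_0(C_r)$. The image of $t_N$ in $\varinjlim h_0(C_r)$ is thus torsion, and so it is zero. For some $r$, then, $t_N$ maps to zero in $h_0(C_r)$. By exactness, it lifts to a stable section of $P\times_GY_r$.
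\end{proof}

\section{Construction of the K\"ahler structure}\label{sec:proof}

In this section, we combine the preceding results to prove Theorem \ref{thm:main}. The remaining step is the following.

\begin{theorem}\label{thm:cocycle}
(Existence) Let $X$ be a CW complex of dimension at most $2n$, let $\xi$ be a complex vector bundle of rank $n$ on $X$, and let $a\in H^2(X;\R)$ be admissible. Then $X$ has a K\"ahler cocycle with $\nu\cong\xi$ and $\kappa=a$.
\end{theorem}

Write $a=\sum_{l=1}^ba_l\,c_1(\xi_l)$, where the $\xi_l$ are line bundles and the $a_l$ are real. The data are pulled back from the $2n$-skeleton of $BU(n)\times(\C P^\infty)^b$, so we may assume that $X$ is finite and connected. Choose a bundle $\xi'$, of rank $n'$ say, such that
\begin{equation}\label{eq:trivial}
\xi\oplus\xi'\oplus\xi_1\oplus\cdots\oplus\xi_b\cong X\times\C^d,\qquad d=n+n'+b.
\end{equation}
These bundles define a principal bundle $P\to X$ with the group $G$ of Section \ref{sec:stable}. Let $R=\C^d$ be the defining representation of $G$. Choose $r$ by Theorem \ref{thm:stable}, and write $A=A_r$, $H=H_r$ and $Y=Y_r$. Put $\ell=r|\mathfrak{S}|$, so that $h^\ell=1$ for all $h\in H$.

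We next choose the data of Section \ref{sec:model}. Let $m=n+d(n+1)$. Partition $\{1,\ldots,m\}$ into sets $I_1,\ldots,I_d$, where $I_p$ contains $n+1$ of the indices greater than $n$, together with the index $p$ if $p\leq n$. Put $\ell_j=1$ for $j\leq n$ and $\ell_j=\ell$ for $j>n$. We let $t=(t_1,\ldots,t_d)\in T$ act on $\C^m$ by
\[
z_j\longmapsto t_p^{\ell_j}z_j,\qquad j\in I_p.
\]
Let $\Pi_0$ consist of the vectors with entries
\[
x_j=\frac{F(j)}{\ell_j\prod_{k\in I_p\setminus\{j\}}(j-k)},\qquad j\in I_p,
\]
where $F$ ranges over the real polynomials of degree less than $n$. Such a polynomial is determined by arbitrary values at any $n$ points, so any $n$ of the $x_j$ are coordinates on $\Pi_0$. Since $|I_p|\geq n+1$, the Lagrange interpolation formula shows that $\sum_{j\in I_p}\ell_jx_j=0$ on $\Pi_0$. This says that the Lie algebra of $T$ maps into $\mathfrak{k}$. The orbits of $T$ in $L$ are therefore tangent to $\Psi^*\mathcal{F}$. On a translate $\Pi$ of $\Pi_0$, the functions
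\begin{equation}\label{eq:levels}
\lambda_p=\sum_{j\in I_p}\ell_jx_j,\qquad1\leq p\leq d,
\end{equation}
are constants, and we can give them any values by choosing $\Pi$.

The group $A$ acts trivially on $z_k$ for $k>n$, so it preserves $\Delta$ and fixes $p_0$. By Point \ref{model3} of Theorem \ref{thm:model}, its action on $\Delta$ extends to an action of $H$ by holomorphic isometries, through the projection of $H$ to $U(n)$. Let $\tilde Y$ be the double mapping cylinder of
\[
G\times_TL\longleftarrow G/A\longrightarrow G/H,
\]
where the left-hand map is $gA\mapsto[g,p_0]$. Let $Z=P\times_G\tilde Y$, which is a bundle over $X$.

\begin{lemma}\label{lem:Z}
For a suitable choice of $\Pi$, the space $Z$ has a K\"ahler cocycle whose class is the pullback of $a$ and whose normal bundle is stably isomorphic to the pullback of $\xi$.
\end{lemma}

\begin{proof}
The bundle $P$ is pulled back from a smooth principal bundle $\hat P\to\hat P/G$ with $\hat P$ closed and simply connected, namely a product of Stiefel manifolds. Let $\hat a$ be the class on $\hat P/G$ given by the same formula as $a$. We construct a cocycle on
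\[
\hat Z=\hat P\times_G\tilde Y=(\hat P\times_TL)\cup(\hat P/A\times[0,1])\cup\hat P/H
\]
and pull it back to $Z$.

\textbf{The cocycle.} Pull the transversely K\"ahler foliation of $L$ back to $\hat P\times L$. The connected group $T$ acts freely, with orbits tangent to the leaves, so the foliation and its transverse structure descend to $\hat P\times_TL$. The manifold $\hat P\times_H\Delta$ also has a transversely K\"ahler foliation, whose leaves are the images of the sets $\hat P\times\{\mathrm{pt}\}$. We restrict its cocycle to $\hat P\times_H\{p_0\}=\hat P/H$. Under the maps
\[
\hat P\times_TL\longleftarrow\hat P\times_A\Delta\longrightarrow\hat P\times_H\Delta,
\]
the two foliations pull back to the same transversely K\"ahler foliation. The two cocycles thus agree on $\hat P/A$, and they glue along the cylinder to a cocycle on $\hat Z$.

\textbf{The class.} By (\ref{eq:levels}), $\alpha$ takes the constant value $\lambda_p$ on the generator of the $p$th circle in $T$. Let $(\vartheta_1,\ldots,\vartheta_d)$ be a connection on $\hat P\to\hat P/T$, normalized to be dual to the generators of the diagonal action on $\hat P\times L$. The form $\alpha-\sum_p\lambda_p\vartheta_p$ is invariant and vanishes on the orbits, so it descends to $\hat P\times_TL$. On that manifold, therefore,
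\[
\kappa=[\omega_L]=\sum_p\lambda_p[d\vartheta_p].
\]
The class $[d\vartheta_p]$ is a fixed nonzero multiple of the first Chern class of the line bundle associated with the character $t_p$. We take $\lambda_p=0$ for $p\leq n+n'$, and we choose the last $b$ constants so that $\kappa$ is the pullback of $\hat a$.

On $\hat P/H$, we have $\kappa=0$, since $\hat P/H$ is a leaf. The pullback of $\hat a$ is also zero there, since $H$ is finite. Finally, $H^1(\hat P/A;\R)=0$. By the Mayer--Vietoris sequence, $\kappa$ is the pullback of $\hat a$ on all of $\hat Z$.

\textbf{The normal bundle.} The normal bundle is associated with a $G$-vector bundle $\nu_0$ on $\tilde Y$. Over $G\times_TL$, this bundle is induced from $\Psi^*\nu(\mathcal{F})$. Over $G/H$, it is induced from the representation $R_0=\C^n$ on which $G$ acts through $U(n)$.

Write the Adams operation $\psi^\ell R$, whose character is $g\mapsto\operatorname{tr}(g^\ell)$, as a difference $R_+-R_-$ of representations of $G$. We claim that there is an isomorphism of $G$-vector bundles on $\tilde Y$,
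\begin{equation}\label{eq:Gbundles}
\nu_0\oplus\C^{m-n}\oplus R_-^{\oplus(n+1)}\cong R_0\oplus R_+^{\oplus(n+1)},
\end{equation}
where a representation stands for the corresponding product bundle.

As a representation of $T$, the space $\C^m$ equals $R_0+(n+1)\psi^\ell R$. Together with (\ref{eq:normal}), this gives (\ref{eq:Gbundles}) over $G\times_TL$. On $H$, the character of $\psi^\ell R$ is the constant $d$, and $m-n=d(n+1)$. This gives (\ref{eq:Gbundles}) over $G/H$. On $G/A$, the two isomorphisms differ by an automorphism of a complex representation of $A$. The group of such automorphisms is a product of complex general linear groups, and so is connected. The isomorphisms can therefore be joined along the cylinder, which proves the claim.

By (\ref{eq:trivial}), the bundle $P\times_GR$ is trivial. Adams operations are polynomials in the exterior powers, so
\[
[P\times_GR_+]-[P\times_GR_-]=\psi^\ell[P\times_GR]=d
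\]
in the $K$-theory of $X$. It follows from (\ref{eq:Gbundles}) that the normal bundle on $Z$ is stably isomorphic to the pullback of $P\times_GR_0=\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
Let $E\to X$ be the homotopy pullback of
\[
(\nu,\kappa):B\Gamma\longrightarrow BU\times K(\R,2)
\]
along $(\xi,a)$. The fiber of $BU(n)\to BU$ is $2n$-connected, so Theorem \ref{thm:conn} shows that $E$ has $n$-connected fibers. By Lemma \ref{lem:Z} and (H1), there is a map $Z\to E$ over $X$.

The projection $G\times_TL\to G/T$ induces a $G$-map $\tilde Y\to Y$. Since $L$ is $2n$-connected, the mapping cone of this map has zero reduced homology, and hence zero stable homotopy, in degrees up to $2n+1$. As $\dim X\leq2n$, the group $h_0$ of the fiberwise cone vanishes. The stable section of degree one given by Theorem \ref{thm:stable} therefore lifts from $P\times_GY$ to $Z$. Its image is a stable section of $E$ of degree one, and by Lemma \ref{lem:desusp}, $E$ has a section.

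This section defines a K\"ahler cocycle on $X$ with $\kappa=a$ and with $\nu$ stably isomorphic to $\xi$. Over a complex of dimension at most $2n$, stably isomorphic complex bundles of rank $n$ are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $n=1$, every compatible almost complex structure is integrable, so assume that $n\geq2$. Let $\xi$ be the bundle $TV$ with an almost complex structure compatible with $\omega$. There is a K\"ahler cocycle on $V$ with $\nu\cong\xi$ and $\kappa=[\omega]$. If $[\omega]$ is admissible, this is Theorem \ref{thm:cocycle}. If $V$ has the homotopy type of a complex of dimension at most $n+1$, it follows from Theorem \ref{thm:conn} by obstruction theory.

By (H2), $V$ has a K\"ahler structure $(J',\omega')$ with $[\omega']=[\omega]$ and $(TV,J')\cong\xi$. A symplectic vector bundle is determined up to isomorphism by its underlying complex bundle. There is thus a formal map $(TV,\omega)\to(TV,\omega')$ covering the identity. Theorem \ref{thm:imm} gives a local diffeomorphism $f:V\to V$ with $f^*\omega'=\omega$. The complex structure $f^*J'$ is integrable, and $\omega$ is a K\"ahler form for it.
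\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The complement of a point in a closed manifold has finitely generated homology, which gives the first statement. For the second, remove a point of the prescribed open set. Since the space of compatible complex structures on a symplectic vector space is contractible, we can modify $J$ on a small ball around that point so that it extends across the point. For the third, enclose the subset in the interior of a compact connected submanifold with boundary, and apply Theorem \ref{thm:main} to this interior.
\end{proof}

\section{The $\R^{2n}$ case}

When the tangent bundle and the cohomology class are trivial, the target of the immersion can be taken to be $\C^n$.

\begin{theorem}
Let $(V,\omega)$ be an open symplectic manifold of dimension $2n$ such that $\omega$ is exact and $TV$ is trivial as a symplectic vector bundle. Then $V$ immerses symplectically in the standard $\C^n$, and $\omega$ is the K\"ahler form of a flat metric. This applies to every symplectic form on $\R^{2n}$.
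\end{theorem}

\begin{proof}
A trivialization of $TV$ is a formal map covering a constant map $V\to\C^n$. Apply Theorem \ref{thm:imm} and pull back the flat K\"ahler structure.
\end{proof}

\begin{remark}
A complete, simply connected, flat K\"ahler manifold is isomorphic to $\C^n$. For the exotic forms of \cite{Gromov85}, the flat metric is therefore necessarily incomplete.
\end{remark}

\section{The case of twisted cotangent bundles}

Let $M$ be a closed connected manifold of positive dimension, let $\beta$ be a smooth closed $2$-form on $M$, and let $\omega^\beta=\omega_{\rm can}-\pi^*\beta$. Here a magnetic tube can serve as the target.

\begin{theorem}
The form $\omega^\beta$ is K\"ahler on all of $T^*M$. The complex structure can be chosen to be the pullback of a magnetic complex structure of Hall and Kirwin under a symplectic immersion of $T^*M$ into an arbitrarily thin tube.
\end{theorem}

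\begin{proof}
Choose a real-analytic structure and an analytic metric on $M$, and let $\beta_0$ be the harmonic representative of $[\beta]$, which is analytic. By \cite{HK}, $\omega^{\beta_0}$ is K\"ahler on every sufficiently thin tube $W$ around the zero-section. The linear path from $\omega^\beta$ to $\omega^{\beta_0}$ consists of cohomologous symplectic forms, and the identity of $T^*M$ is homotopic to a map into $W$. That map is therefore covered by a formal map $(T^*M,\omega^\beta)\to(W,\omega^{\beta_0})$, and it pulls $[\omega^{\beta_0}]$ back to $[\omega^\beta]$. Theorem \ref{thm:imm} gives the immersion.
\end{proof}

\begin{remark}
The resulting complex structure is in general not adapted to the magnetic flow. Already for $\beta=0$, an adapted complex structure on the entire bundle forces the metric to have nonnegative sectional curvature \cite{LS}.
\end{remark}

\end{document}
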